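\documentclass[reqno, 10pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{rmk}{Remark}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\na}{\nabla}
\newcommand{\pa}{\partial}
\newcommand{\cA}{\mathcal{A}}

\begin{document}

\title[Cigar limits of ancient Ricci flows]{Derivative estimates and cigar limits of nonnegatively curved ancient Ricci flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we study ancient solutions to the Ricci flow with bounded nonnegative curvature, without any noncollapsing assumption. We prove that, in every dimension, Hamilton's cigar soliton is the only obstruction to Perelman's derivative estimates: either $|\na^kRm|\le C_kR^{1+k/2}$ for all $k$, or a sequence of rescalings converges in normal coordinates to the product of the cigar with $\R^{n-2}$. Nonnegative curvature may be understood as weakly PIC1, and no sign condition is needed in dimension three. As applications, we obtain uniform derivative estimates for pinched and for Type I ancient solutions, and a dichotomy for the curvature decay of gradient steady Ricci solitons.
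\end{abstract}

\maketitle

\section{Introduction}

A solution $(M^n,g(t))$ to the Ricci flow
\[
\pa_t g=-2Rc
\]
is called {\it ancient} if it is defined for all $t\in(-\infty,0]$. Such solutions arise as limits of dilations about singularities. A basic example is Hamilton's {\it cigar soliton} \cite{Ha88}, the steady soliton $\Sigma=(\R^2,g_\Sigma)$ given in polar coordinates by
\begin{equation}\label{eq:cigar}
g_\Sigma=ds^2+4\tanh^2(s/2)\,d\theta^2,\qquad R=\cosh^{-2}(s/2).
\end{equation}

Perelman \cite{Pe02} proved that complete, nonflat, $\kappa$-noncollapsed ancient solutions with bounded nonnegative curvature operator satisfy the scale-invariant estimates
\begin{equation}\label{eq:Perelman}
|\na^kRm|\le C_k\,R^{1+k/2},\qquad k\ge1,
\end{equation}
where $C_k=C(n,k,\kappa)$. They say that the scalar curvature at a single point controls the geometry nearby. They are a starting point for the classification of $\kappa$-noncollapsed ancient solutions in dimension three \cite{Br20,BDS21}, and for the classification under uniformly positive isotropic curvature \cite{BN23,CL23,BT26}. On the cigar, however, $|\na R|^2=R^2(1-R)$, so \eqref{eq:Perelman} fails at infinity.

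Much less is known about collapsed solutions. In dimension three, the cigar was singled out as the troublesome limit in Hamilton's analysis of singularities \cite{Ha95}; see also Chow-Glickenstein-Lu \cite{CGL06} on collapsing sequences. Lai \cite{Lai24,Lai25} constructed the three-dimensional flying wings, and showed that every positively curved three-dimensional steady soliton other than the Bryant soliton has $\Sigma\times\R$ as a limit. In higher dimensions, Cheng-Zhang \cite{CZ21} gave conditions under which positively curved Type I ancient solutions are noncollapsed. Munteanu-Sung-Wang \cite{MSW19} and Chan-Zhu \cite{ChZ22} studied the alternative between linear and exponential curvature decay on steady solitons, assuming a uniform decay rate.

The picture is more complete for the mean curvature flow. Building on X.-J. Wang \cite{Wa11}, Bourni-Langford-Lynch \cite{BLL23} proved that a convex ancient solution is collapsed exactly when it has a Grim hyperplane as a limit. The literal analogue for the Ricci flow is false. Indeed, Bakas-Kong-Ni \cite{BKN12} exhibited collapsed ancient solutions with positive curvature operator on odd-dimensional spheres which are homogeneous, and hence have no cigar limit. These solutions do satisfy \eqref{eq:Perelman}. This leaves the following question: {\it is the cigar the only obstruction to Perelman's derivative estimates?} We show that the answer is yes in all dimensions.

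\begin{defn}\label{def:class}
We denote by $\cA_n$, $n\ge2$, the class of connected, complete, nonflat ancient solutions $(M^n,g(t))_{t\le0}$ which have bounded curvature on compact time intervals and which, if $n\ge4$, are weakly PIC1 (that is, $M\times\R$ has nonnegative isotropic curvature).
\end{defn}

Since we have no injectivity radius bound, limits are taken on tangent spaces.

\begin{defn}\label{def:limit}
Complete pointed manifolds $(M_i^n,h_i,y_i)$ {\it converge to $\Sigma\times\R^{n-2}$ in normal coordinates} if, for suitable linear isometries $T_{y_i}M_i\cong\R^n$,
\[
\exp_{y_i}^*h_i\longrightarrow g_\Sigma+g_{\R^{n-2}}\qquad\text{in }C^\infty_{\rm loc}(\R^n).
\]
A solution $(M,g(t))$ {\it has a cigar limit} if $(M,R(y_i,t_i)g(t_i),y_i)$ converges in this sense for some sequence $(y_i,t_i)$.
\end{defn}

Our main result is stated for sequences of solutions.

\begin{thm}\label{thm:main}
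Let $(M_i,g_i(t))$ be a sequence in $\cA_n$ such that
\[
\sup_{M_i\times(-\infty,0]}\frac{|\na Rm|}{R^{3/2}}\longrightarrow\infty,
\]
where the suprema may be infinite. Then, after passing to a subsequence, there are points $(y_i,t_i)$ such that, with $Q_i=R(y_i,t_i)$, the manifolds $(M_i,Q_ig_i(t_i),y_i)$ converge to $\Sigma\times\R^{n-2}$ in normal coordinates. Moreover, $|t_i|Q_i\to\infty$.
\end{thm}

For a single solution, this gives the following characterization.

\begin{thm}\label{thm:equiv}
For $(M,g(t))\in\cA_n$, the following are equivalent:
\begin{itemize}
\item[(a)] $(M,g(t))$ has no cigar limit;
\item[(b)] for each $k\ge1$, the estimate \eqref{eq:Perelman} holds with some constant $C_k$;
\item[(c)] $|\na R|\le CR^{3/2}$ for some constant $C$;
\item[(d)] $\pa_tR\le CR^2$ for some constant $C$.
\end{itemize}
\end{thm}

\begin{rmk}
Among complete nonflat ancient solutions with bounded curvature, $\cA_n$ contains all those of dimension three and all those with nonnegative curvature operator. By Y. Li \cite{Li24}, it also contains the K\"ahler ones with nonnegative bisectional curvature. By the examples of \cite{BKN12}, $\kappa$-noncollapsing cannot be added to the list in Theorem \ref{thm:equiv}.
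\end{rmk}

Every solution in $\cA_n$ satisfies $|Rc|^2\le\frac12R^2$, with equality on $\Sigma\times\R^{n-2}$. Thus the pinching constant in our next result is optimal.

\begin{cor}\label{cor:uniform}
Let $(M,g(t))\in\cA_n$ and $\epsilon>0$. Suppose that one of the inequalities
\[
|Rc|^2\le\left(\tfrac12-\epsilon\right)R^2,\qquad |t|R\le\epsilon^{-1}
\]
holds on all of $M\times(-\infty,0]$. Then \eqref{eq:Perelman} holds with $C_k=C(n,k,\epsilon)$.
\end{cor}

Cigar limits can also be detected from the curvature at one point, or along one sequence of points.

\begin{cor}\label{cor:backward}
Let $(M,g(t))\in\cA_n$. If $\liminf_{t\to-\infty}|t|R(x,t)=0$ for some $x\in M$, then $(M,g(t))$ has a cigar limit along a sequence of times $t_i\to-\infty$.
\end{cor}

\begin{cor}\label{cor:steady}
Let $(M^n,g,f)$ be a complete nonflat gradient steady Ricci soliton, $Rc+\na^2f=0$, with $f$ bounded above. If $n\ge4$, suppose that it is weakly PIC1. Fix $p\in M$. Then either $(M,g)$ has a cigar limit, or there is $c>0$ such that
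\[
R(x)\ge\frac{c}{1+d(p,x)}\qquad\text{for all }x\in M.
\]
\end{cor}

\begin{rmk}
Deng-Zhu \cite{DZ18} proved such a lower bound for $\kappa$-noncollapsed steady solitons with nonnegative curvature operator, positive Ricci curvature and an equilibrium point. In contrast with \cite{MSW19,ChZ22}, no decay of the curvature is assumed in Corollary \ref{cor:steady}.
\end{rmk}

Our approach is motivated by the work of Cao-Xie \cite{CX25} on asymptotically conical expanders, which in turn draws on Spruck-Xiao \cite{SX20}. Their method is to divide a least curvature eigenvalue, which is a supersolution, by the scalar curvature. The ratio is evaluated on the asymptotic cone, and Calabi's barrier maximum principle carries this information to the interior \cite[Lemma 5.1]{CX25}. We apply this scheme to the least eigenvalue $G$ of the tensor $\frac R2g-Rc$. The role of the cone is played by the almost flat regions where \eqref{eq:Perelman} fails, in which we find points with $G/R$ tending to zero.

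Unlike in \cite{CX25}, we have to transport the {\it vanishing} of the ratio rather than its sign, and this requires a rate. We obtain one by maximizing $R$ against a Gaussian whose exponent is close to the critical one in Hamilton's Harnack inequality. This produces points with $R\approx\delta$ and $G\le C\delta^2$. A second maximization finds, at distance $O(\log\delta^{-1})$, a region where $R\approx1$, and a barrier shows that $\min G\le C\delta^{1/3}$ there. The cigar appears as $\delta\to0$.

\medskip
\noindent{\bf Organization of the Paper.} Section \ref{sec:pre} collects the known results that we use. Section \ref{sec:lemmas} contains three lemmas on curvature ratios in almost flat regions. Theorem \ref{thm:main} is proved in Section \ref{sec:proof}, and the remaining results in Section \ref{sec:app}. The Appendix gives a criterion for convergence to the cigar.

\section{Preliminaries}\label{sec:pre}

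We write $Rm$, $Rc$ and $R$ for the Riemann, Ricci and scalar curvatures, and $d_t$ and $B_t(x,r)$ for the distance and the closed balls of $g(t)$. Unless indicated otherwise, $c$ and $C$ are positive constants depending only on $n$.

\subsection{The Harnack inequality}
Every solution in $\cA_n$ has nonnegative complex sectional curvature. This is due to B.-L. Chen \cite{Ch09} for $n\le3$, and to Bamler-Cabezas-Rivas-Wilking \cite[Lemma 4.2]{BCW19} for $n\ge4$; see also \cite[Proposition 6.2]{LN20}. In particular, the sectional curvature is nonnegative, distances are nonincreasing in $t$, and
\begin{equation}\label{eq:basic}
0\le Rc\le\tfrac R2g,\qquad 2|Rc|^2\le R^2,\qquad |Rm|\le CR.
\end{equation}
Since $\pa_tR=\Delta R+2|Rc|^2$ and the solution is nonflat, the maximum principle gives $R>0$ everywhere.

\begin{lem}[Hamilton \cite{Ha93}, Brendle \cite{Br09}]\label{lem:harnack}
On a solution in $\cA_n$, for every vector $V$,
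\begin{equation}\label{eq:harnack}
\pa_tR+2\langle\na R,V\rangle+2Rc(V,V)\ge0.
\end{equation}
\end{lem}

Hence $\pa_tR\ge0$, and $R$ is bounded on $M\times(-\infty,0]$. Taking $V=\frac12\dot\gamma$ along a path $\gamma$ and using \eqref{eq:basic}, we get $\frac{d}{dt}\log R\ge-\frac14|\dot\gamma|^2$. Therefore
\begin{equation}\label{eq:integrated}
R(y,s)\le R(x,t)\exp\left(\frac{d_s(x,y)^2}{4(t-s)}\right),\qquad s<t.
\end{equation}

\subsection{Derivative estimates and local limits}
As $\pa_tR\ge0$, a curvature bound on a ball holds at all earlier times. Shi's local estimates (see \cite[Theorem 1.4.2]{CZ06}) therefore take the following form.

\begin{lem}\label{lem:shi}
Suppose a solution in $\cA_n$ satisfies $R\le K$ on $B_t(x,r)$ at time $t$, and $Kr^2\le A$. Then $|\na^kRm|\le C(n,k,A)Kr^{-k}$ on $B_t(x,r/2)\times(-\infty,t]$.
\end{lem}

Consider a sequence in $\cA_n$ with $R\le K$ on $B_{t_i}(x_i,1)$ at time $t_i$. There is $r=r(n,K)>0$ such that the exponential map of $g_i(t_i)$ at $x_i$ is a local diffeomorphism on the ball $B(2r)\subset\R^n$, and a subsequence of the pullbacks of $g_i(t_i+t)$ converges smoothly to a Ricci flow on $B(2r)\times(-\infty,0]$. We call this flow a {\it local limit} at $(x_i,t_i)$. It has nonnegative sectional curvature and satisfies \eqref{eq:harnack}.

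\subsection{The least eigenvalue of the Einstein tensor}
Let $\lambda_1\le\dots\le\lambda_n$ be the Ricci eigenvalues, and set
\[
G:=\tfrac R2-\lambda_n\ge0.
\]

\begin{lem}\label{lem:G}
On a possibly incomplete Ricci flow with nonnegative sectional curvature, $(\pa_t-\Delta)G\ge0$ in the barrier sense. If $G=0$ and $R>0$ at a point after the initial time, then $Rc$ has rank two there.
\end{lem}

\begin{proof}
At a given point, choose a Ricci eigenframe $\{e_j\}$ and put $K_j=R_{jnjn}$ for $j<n$. Extend $e_n$ to a unit vector field by radial parallel transport in space and by Uhlenbeck's trick in time. Then $\tilde G=\frac R2-Rc(e_n,e_n)$ is smooth and touches $G$ from above. Since $\lambda_n=\sum K_j$, at the given point we have
\[
(\pa_t-\Delta)\tilde G=|Rc|^2-2\sum_{j<n}K_j\lambda_j=2\sum_{i<j<n}K_iK_j+\sum_{j<n}(\lambda_j-K_j)^2\ge0.
\]
If $G=0$ there, then $\tilde G$ has a minimum, so the right side vanishes. Hence $\lambda_j=K_j$ for $j<n$, and at most one $K_j$ is nonzero.
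\end{proof}

\begin{lem}\label{lem:spread}
Consider a sequence in $\cA_n$ with $R\le K$ on $B_{t_i}(x_i,1)$ at time $t_i$. If $G(x_i,t_i)\to0$, then $G\to0$ uniformly on $B_{t_i}(x_i,r)\times[t_i-1,t_i]$, where $r=r(n,K)$.
\end{lem}

\begin{proof}
On any local limit, $G$ vanishes at $(0,0)$. By Lemma \ref{lem:G} and the strong maximum principle, it vanishes identically.
\end{proof}

\subsection{Ancient solutions of the heat equation}
Finally, we need the Widder type representation formula.

\begin{lem}[see \cite{LZ19}]\label{lem:widder}
Every nonnegative solution of the heat equation on $\R^n\times(-\infty,T)$ has the form
\[
u(x,t)=\int_{\R^n}e^{\langle\zeta,x\rangle+|\zeta|^2t}\,d\mu(\zeta)
\]
for a nonnegative Borel measure $\mu$.
\end{lem}

\section{Curvature ratios in almost flat regions}\label{sec:lemmas}

\subsection{Sharpness of the Harnack exponent}
We first show that, where the gradient estimate fails, the constant $\frac14$ in \eqref{eq:integrated} cannot be lowered.

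\begin{lem}\label{lem:seed}
Let $(M_i,g_i(t))\in\cA_n$ and $x_i\in M_i$, with $R_i:=R(x_i,0)\to0$. Suppose that, for some fixed $a>0$,
\[
R(\cdot,0)\le a^{-1}R_i\ \text{ on }B_0(x_i,a),\qquad |\na Rm|(x_i,0)\ge aR_i.
\]
Then there is a subsequence with the following property. For every $\alpha\in(0,\frac14)$ and $N>0$ there is $\tau>0$ such that, for all large $i$, some $y_i\in M_i$ satisfies
\[
\log\frac{R(y_i,-\tau)}{R_i}-\alpha\frac{d_{-\tau}(x_i,y_i)^2}{\tau}-\log(1+\tau)\ge N.
\]
\end{lem}

\begin{proof}
By Lemma \ref{lem:shi}, $|\na^kRm|(x_i,t)\le C(n,k,a)R_i$ for $t\le0$. By the evolution equation of $\na Rm$, there is then a fixed $\epsilon>0$ with $|\na Rm|(x_i,-2\epsilon)\ge\frac a2R_i$. By \eqref{eq:integrated} and Lemma \ref{lem:shi}, for every $L$ we also have
\[
|\na^kRm|\le C(n,k,\epsilon,L)R_i\qquad\text{on }B_{-\epsilon}(x_i,L)\times(-\infty,-\epsilon].
\]

Pull back the flows by the exponential map of $g_i(-\epsilon)$ at $x_i$. They converge to the static Euclidean metric on $\R^n\times(-\infty,-\epsilon]$. Along a subsequence, $Rm/R_i$ converges smoothly to a tensor $S$. The quadratic terms in the evolution equation of $Rm$ are $O(R_i^2)$, so $\pa_tS=\Delta S$.

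The limit $u$ of $R/R_i$ is a nonnegative ancient solution of the heat equation, and $|S|\le Cu$. If $u$ were constant, then $S$ would be a bounded ancient solution, hence constant. This contradicts $\na S(0,-2\epsilon)\ne0$. So the measure $\mu$ of Lemma \ref{lem:widder} has a point $\zeta_0\ne0$ in its support. For every $\eta>0$,
\[
u(2\tau\zeta_0,-\tau)=\int e^{\tau(|\zeta_0|^2-|\zeta-\zeta_0|^2)}d\mu(\zeta)\ge e^{\tau(|\zeta_0|^2-\eta^2)}\mu\{|\zeta-\zeta_0|<\eta\}.
\]
Choose $\eta^2<(1-4\alpha)|\zeta_0|^2$. Then
\[
\log u(2\tau\zeta_0,-\tau)-4\alpha\tau|\zeta_0|^2-\log(1+\tau)\to\infty\qquad\text{as }\tau\to\infty.
\]
Fix a large $\tau$ and let $y_i=\exp_{x_i}(2\tau\zeta_0)$. Since $d_{-\tau}(x_i,y_i)\le2\tau|\zeta_0|+o(1)$, the lemma follows.
\end{proof}

\subsection{The ratio $G/R$ at a weighted maximum}
The next lemma is the main computation of the paper.

\begin{lem}\label{lem:max}
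Let $(M,g(t))\in\cA_n$, $x\in M$, $0<\delta\le\frac15$ and $\alpha=\frac{1-\delta}4$. Let $p$ be a smooth nondecreasing function on an interval $(0,T)$, $T\le\infty$. Suppose that
\[
\Psi(y,\tau)=\log R(y,-\tau)-\alpha\frac{d_{-\tau}(x,y)^2}{\tau}-p(\tau)
\]
attains its maximum over $M\times(0,T)$ at $(y,\tau)$, and that $d:=d_{-\tau}(x,y)\ge\sqrt\tau$. Put $\xi=2\alpha d/\tau$ and $Q=R(y,-\tau)$. Let $\gamma:[0,d]\to M$ be a unit speed minimizing geodesic of $g(-\tau)$ from $x$ to $y$. Then, at time $-\tau$:
\begin{itemize}
\item[(i)] $R\le Q$ along $\gamma$, and $\int_\gamma R\le2Q/\xi$;
\item[(ii)] $|\na R|=\xi Q$ and $G/R\le\delta/2$ at $y$;
\item[(iii)] $Q\le C\delta\xi^2$;
\item[(iv)] $\delta\xi^2\le2Q+\frac n{2\tau}+p'(\tau)$.
\end{itemize}
\end{lem}

\begin{proof}
(i) By maximality,
\[
R(\gamma(\rho))\le Qe^{-\alpha(d^2-\rho^2)/\tau}\le Qe^{-\xi(d-\rho)/2},
\]
which gives both assertions.

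\smallskip
(ii) Set $I=\int_\gamma Rc(\gamma',\gamma')\ge0$. Following Calabi \cite{Ca58}, replace $d_t(x,\cdot)$ by the $g(t)$-length of $\gamma|_{[0,\epsilon]}$ plus $d_t(\gamma(\epsilon),\cdot)$. This is a smooth upper barrier near $(y,-\tau)$. At that point its gradient is $\gamma'$, its time derivative is $-I$, and its Laplacian is at most $(n-1)/(d-\epsilon)$. The modified $\Psi$ still has a local maximum. Letting $\epsilon\to0$, we obtain at $(y,-\tau)$
\begin{equation}\label{eq:critical}
\na\log R=\xi\gamma',\qquad\Delta\log R\le\frac n{2\tau},\qquad\pa_t\log R=\frac{\xi^2}{1-\delta}-\xi I-p'(\tau).
\end{equation}
Write $Rc(\gamma',\gamma')=\frac\beta2Q$ at $y$, so that $\beta\le1$. Since $\xi>0$, minimizing \eqref{eq:harnack} over multiples of $\gamma'$ shows that $\beta>0$ and $\pa_t\log R\ge\xi^2/\beta$. Comparing with \eqref{eq:critical}, we get
\begin{equation}\label{eq:beta}
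\beta\ge1-\delta,\qquad I\le\frac{\delta}{1-\delta}\,\xi\le2\delta\xi.
\end{equation}
In particular, $G/R\le(1-\beta)/2\le\delta/2$.

\smallskip
(iii) Let $r=\min\{Q^{-1/2},\xi^{-1}\}$. From $d^2\ge\tau$ and $\alpha\ge\frac15$ we have $r\le\frac52d$ and $\alpha r^2/\tau\le\frac54$. By maximality, on $B_{-\tau}(y,r)$,
\[
\log(R/Q)\le\xi r+\alpha r^2/\tau\le3.
\]
By Lemma \ref{lem:shi}, $|\na Rm|\le CQ/r$ on $B_{-\tau}(y,r/2)$. As $\beta\ge\frac45$, it follows that $Rc(\gamma',\gamma')\ge Q/4$ on a final piece of $\gamma$ of length $cr$. Hence $cQr\le I\le2\delta\xi$ by \eqref{eq:beta}. For either value of $r$, this yields $Q\le C\delta\xi^2$.

\smallskip
(iv) By \eqref{eq:basic} and \eqref{eq:critical},
\[
\frac{\xi^2}{1-\delta}-\xi I-p'(\tau)=\Delta\log R+|\na\log R|^2+\frac{2|Rc|^2}R\le\frac n{2\tau}+\xi^2+Q.
\]
By (i) and \eqref{eq:basic}, $\xi I\le Q$. This proves (iv).
\end{proof}

\subsection{A barrier along a moving ball}
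Our last lemma limits the rate at which $G$ can decay along a path. The size of the constant $\frac13$ below will matter.

\begin{lem}\label{lem:barrier}
Let $(M,g(t))\in\cA_n$, $\ell=20n+32$ and $v\ge1$. Let $q:[t_1,t_2]\to M$ be a curve with speed at most $v$ with respect to $g(t_1)$. Suppose that $R(\cdot,t)\le\frac1{10\ell}$ on $B_t(q(t),\ell)$ for all $t\in[t_1,t_2]$. Then
\[
G(q(t_2),t_2)\ge m\,e^{-v^2(t_2-t_1)/3},\qquad\text{where } m=\min_{B_{t_1}(q(t_1),\ell)}G(\cdot,t_1).
\]
\end{lem}

\begin{proof}
We may assume $m>0$. Put $\lambda=\frac{11}{20}v$ and $\nu=\lambda^2+\frac1{100}$, so that $\nu<v^2/3$. Let $\phi=1$ on $[0,20n]$, let
\begin{equation}\label{eq:phi}
\phi(20n+\rho)=e^{-\lambda\rho}\left(\cos\frac\rho{10}+10\lambda\sin\frac\rho{10}\right)
\end{equation}
up to the first zero, which occurs at some $\rho<10\pi<32$, and let $\phi=0$ afterwards. Then $\phi$ is nonincreasing, and \eqref{eq:phi} solves $\phi''+2\lambda\phi'+\nu\phi=0$. Define
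\[
w(z,t)=m\,e^{-v^2(t-t_1)/3}\phi(\varrho),\qquad\varrho=d_t(q(t),z).
\]
It suffices to prove $G\ge w$. Suppose not. Then $G-w$ has a negative minimum on $M\times[t_1,t_2]$ at a point $(z_0,t_0)$ with $t_0>t_1$ and $w>0$.

\smallskip
\noindent{\bf Case 1: $\varrho<20n$.} Near $(z_0,t_0)$ the function $w$ depends only on $t$, and $(\pa_t-\Delta)w<0$. Together with Lemma \ref{lem:G}, this contradicts minimality.

\smallskip
\noindent{\bf Case 2: $\varrho\ge20n$.} For $t\le t_0$ we have $\varrho(z,t)\le v(t_0-t)+d_t(q(t_0),z)$. Applying Calabi's construction to the last term, we get a smooth upper barrier $\tilde\varrho$ for $\varrho$, valid for $t\le t_0$. At $(z_0,t_0)$ it satisfies $\Delta\tilde\varrho\le\frac1{20}$ and, by the curvature bound, $\pa_t\tilde\varrho\ge-v-\frac1{20}$. Thus $(\pa_t-\Delta)\tilde\varrho\ge-2\lambda$.

Define $\tilde w$ by substituting $\tilde\varrho$ for $\varrho$ in $w$ and using the formula \eqref{eq:phi} for $\phi$. This formula has a local maximum equal to $1$ at $\rho=0$. So $\tilde w$ is a smooth lower barrier for $w$, even if $\varrho(z_0,t_0)=20n$. As $\phi'\le0$, at $(z_0,t_0)$ we have
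\[
(\pa_t-\Delta)\tilde w\le m\,e^{-v^2(t_0-t_1)/3}\left(-\frac{v^2}3\phi-2\lambda\phi'-\phi''\right)=\left(\nu-\frac{v^2}3\right)w<0.
\]
By Lemma \ref{lem:G}, this again contradicts minimality.
\end{proof}

\section{The proof of Theorem \ref{thm:main}}\label{sec:proof}

We divide the proof into four parts, and pass to subsequences without changing notation.

\medskip
\noindent{\bf Part I:} There are points at which $R\approx1/k$ and $G/R\le1/k$.

\smallskip
Let $F=|\na Rm|^2/R^2$. By hypothesis, there are $\Lambda_i\to\infty$ and points $x$ in the $i$-th solution at which $F\ge\Lambda_iR$. We work in the time slice containing $x$. If some $z\in B(x,F(x)^{-1/2})$ has $F(z)>\max\{4F(x),\Lambda_iR(z)\}$, replace $x$ by $z$. The displacements are summable, so by completeness this process stops at some point $x_i$.

Shift time and rescale so that this slice is $t=0$ and $F(x_i,0)=1$, and discard all later times. Then $R(x_i,0)\le\Lambda_i^{-1}$. At points of $B_0(x_i,1)$ where $R\le2R(x_i,0)$ we have $F\le4$, and hence $|\na\log R|\le C$. So $R\le2R(x_i,0)$ on $B_0(x_i,c)$, and Lemma \ref{lem:seed} applies.

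For each large integer $k$, take $\delta=1/k$, $\alpha=\frac{1-\delta}4$ and $p(\tau)=\log(1+\tau)$. By Lemma \ref{lem:seed}, we may choose $i=i_k$, increasing in $k$, so that the function $\Psi$ of Lemma \ref{lem:max}, centered at $x=x_{i_k}$, satisfies
\[
\sup\Psi\ge\log R(x,0)+k^2.
\]
The supremum is attained. Indeed, $R$ is bounded, so $\tau$ and $d^2/\tau$ are bounded along a maximizing sequence. If $\tau\to0$ along it, then $y\to x$ and $\limsup\Psi\le\log R(x,0)$, which is impossible.

At a maximum point $(y_k,\tau)$, the inequality \eqref{eq:integrated} gives $k^2\le\frac\delta4d^2/\tau$. Hence $d^2\ge\tau$ and $\xi^2\tau=4\alpha^2d^2/\tau\ge k^2$. Since $p'\le1/\tau$, for large $k$ we have $\frac n{2\tau}+p'\le\frac12\delta\xi^2$. By Lemma \ref{lem:max}, $\frac14\delta\xi^2\le Q\le C\delta\xi^2$.

Now rescale so that $\xi=1$, and shift time so that the maximum point is $(y_k,0)$. Call the resulting flow $g_k(t)$, $t\le0$, and put $R_k=R(y_k,0)$. Then
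\begin{equation}\label{eq:tail}
\frac1{4k}\le R_k\le\frac Ck,\qquad|\na R|(y_k,0)=R_k,\qquad G(y_k,0)\le\frac{R_k}{2k}\le\frac C{k^2}.
\end{equation}

\noindent{\bf Claim.} For large $k$, all $0\le\sigma\le\sqrt k$ and all points $z$,
\begin{equation}\label{eq:profile}
\log\frac{R(z,-\sigma)}{R_k}\le d-\sigma+\frac{d^2}{k^2}+1,\qquad\text{where }d=d_{-\sigma}(y_k,z).
\end{equation}

\noindent{\it Proof of Claim.} Let $\tau_k\ge k^2$ be the rescaled value of $\tau$. Then $D:=d_0(x,y_k)=\tau_k/(2\alpha)$. Let $\gamma$ be the geodesic of Lemma \ref{lem:max}. By \eqref{eq:basic} and $\pa_tR\ge0$, its speed with respect to $g_k(-\sigma)$ is at most $e^{\sigma R(\gamma,0)/2}$. Since $\sigma R_k\to0$, Lemma \ref{lem:max}(i) gives
\[
d_{-\sigma}(x,y_k)\le D+\sigma\int_\gamma R\le D+2\sigma R_k\le D+\tfrac12.
\]
Thus $d_{-\sigma}(x,z)\le D+\rho$ with $\rho=d+\frac12$. The penalty $p$ increases by at most $\sigma/\tau_k$ between the times $0$ and $-\sigma$. So maximality gives
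\[
\log\frac{R(z,-\sigma)}{R_k}\le\alpha\left[\frac{(D+\rho)^2}{\tau_k+\sigma}-\frac{D^2}{\tau_k}\right]+\frac\sigma{\tau_k}=\rho-\frac\sigma{4\alpha}+\frac{\alpha(\rho-\frac\sigma{2\alpha})^2}{\tau_k+\sigma}+\frac\sigma{\tau_k}.
\]
The last two terms add up to at most $d^2/k^2+C/k$, and $4\alpha<1$. This proves the Claim.

\medskip
\noindent{\bf Part II:} There is a region with $R\approx1$ within distance $C\log k$.

\smallskip
Choose a smooth nondecreasing function $p_k$ on $(0,\sqrt k)$ which vanishes on $(0,\sqrt k/2]$ and tends to infinity at $\sqrt k$. Consider
\[
\Psi_k(z,\sigma)=\log\frac{R(z,-\sigma)}{R_k}-\frac{d_{-\sigma}(y_k,z)^2}{5\sigma}-p_k(\sigma).
\]
Up to an additive constant, this is the function of Lemma \ref{lem:max} with $\delta=\alpha=\frac15$. By \eqref{eq:tail} and \eqref{eq:profile}, Lemma \ref{lem:seed} applies to $(g_k,y_k)$. Hence $\sup\Psi_k\to\infty$ along a subsequence. As in Part I, the supremum is attained at a point $(z_k,\sigma_k)$. Write
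\[
d_{-\sigma_k}(y_k,z_k)=v_k\sigma_k,\qquad Q_k=R(z_k,-\sigma_k).
\]
By \eqref{eq:integrated}, $v_k^2\sigma_k\to\infty$. For large $k$ we have $\Psi_k(z_k,\sigma_k)\ge1$ and $30\sigma_k\le k^2$. So \eqref{eq:profile} gives $v_k^2/5\le v_k-1+v_k^2/30$. Therefore
\begin{equation}\label{eq:speed}
1\le v_k\le5,\qquad\sigma_k\to\infty.
\end{equation}

We apply Lemma \ref{lem:max}, where now $\xi=\frac25v_k$. By (iii), $Q_k\le C$. Since $\Psi_k(z_k,\sigma_k)\ge0$, it follows from \eqref{eq:tail} that
\begin{equation}\label{eq:action}
v_k^2\sigma_k\le5\log(Q_k/R_k)\le5\log(Ck).
\end{equation}
In particular, $p_k=p_k'=0$ at $\sigma_k$ for large $k$. Then (iv) and \eqref{eq:speed} give
\begin{equation}\label{eq:front}
c_0\le Q_k\le C,\qquad c_0=c_0(n)>0.
\end{equation}
By maximality, for $0<\sigma\le\sigma_k$ and all $z$,
\begin{equation}\label{eq:profile2}
\log\frac{R(z,-\sigma)}{Q_k}\le\frac15\left[\frac{d_{-\sigma}(y_k,z)^2}\sigma-v_k^2\sigma_k\right].
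\end{equation}

For $L>0$, define
\[
\Omega_k(L)=\{(z,t):\ -\sigma_k\le t\le-\sigma_k+L,\ d_t(z_k,z)\le L\}.
\]
On this set $d_t(y_k,z)\le v_k\sigma_k+L$. Hence, by \eqref{eq:speed}, \eqref{eq:front} and \eqref{eq:profile2},
\begin{equation}\label{eq:control}
R\le C(n,L)\quad\text{on }\Omega_k(L)\text{, for all large }k.
\end{equation}

\medskip
\noindent{\bf Part III:} For every $L$, we have $\sup_{\Omega_k(L)}G\to0$.

\smallskip
Let $\gamma_k$ be a unit speed minimizing geodesic of $g_k(-\sigma_k)$ from $y_k$ to $z_k$. Set $q(-\sigma)=\gamma_k(v_k\sigma)$ for $0\le\sigma\le\sigma_k$. This curve has speed at most $v_k$ with respect to each $g_k(t)$, $t\ge-\sigma_k$. We check the curvature hypothesis of Lemma \ref{lem:barrier} on the interval $[-\sigma_k+T,0]$, for a suitable fixed $T\ge L$.

If $z\in B_{-\sigma}(q(-\sigma),\ell)$, then $d_{-\sigma}(y_k,z)\le v_k\sigma+\ell$. For $\sigma\le1$, \eqref{eq:profile} gives $R(z,-\sigma)\le CR_k\to0$. For $1\le\sigma\le\sigma_k-T$, \eqref{eq:speed} and \eqref{eq:profile2} give
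\[
\log\frac{R(z,-\sigma)}{Q_k}\le-\frac T5+2\ell+\frac{\ell^2}5.
\]
So the hypothesis holds for all large $k$, once $T=T(n,L)$ is large enough.

Let $m_k$ be the minimum of $G$ over the ball of radius $\ell$ about $q(-\sigma_k+T)$ at time $-\sigma_k+T$. By Lemma \ref{lem:barrier}, \eqref{eq:tail} and \eqref{eq:action},
\[
m_k\le e^{v_k^2\sigma_k/3}\,G(y_k,0)\le Ck^{5/3}k^{-2}\longrightarrow0.
\]
Thus $G\to0$ along a sequence of points at time $-\sigma_k+T$ which lie within distance $5T+\ell$ of $z_k$.

In view of \eqref{eq:control}, we may now apply Lemma \ref{lem:spread} repeatedly. We apply it first along a minimizing geodesic from these points to $z_k$, next along $\{z_k\}\times[-\sigma_k,-\sigma_k+T]$ backward in time, and finally along minimizing geodesics from $z_k$ in each time slice. The number of steps is bounded independently of $k$. This completes Part III.

\medskip
\noindent{\bf Part IV:} Locating the tip of the cigar.

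\smallskip
Fix an integer $j\ge1$. For a point $(w,s)$ with $Q=R(w,s)$, let
\[
P_j(w,s)=\{(z,t):\ s\le t\le s+Q^{-1},\ d_t(w,z)\le jQ^{-1/2}\}.
\]
Start from $(w,s)=(z_k,-\sigma_k)$. As long as $P_j(w,s)$ contains a point at which $R>(1+\frac1j)Q$, replace $(w,s)$ by that point. After $m$ steps, $Q\ge c_0(1+\frac1j)^m$ by \eqref{eq:front}. Summing geometric series, and recalling that distances do not increase with time, we see that all the sets $P_j(w,s)$ so obtained lie in $\Omega_k(L_j)$, with $L_j$ independent of $k$.

By \eqref{eq:speed} and Part III, we can choose $k=k_j$, increasing in $j$, so that $\sigma_k\ge L_j+j$ and $G\le c_0/j$ on $\Omega_k(L_j)$. Since $R$ is bounded, the process stops at a point $(w_j,s_j)$.

Rescale $g_{k_j}$ by $Q=R(w_j,s_j)$, and shift time so that $s_j+Q^{-1}$ becomes $0$. The resulting flows satisfy the hypotheses of Lemma \ref{lem:cigar}. Hence their time $0$ slices converge to $\Sigma\times\R^{n-2}$ in normal coordinates, and $R(w_j,0)\to1$. In this scale, the original solution exists for a further time of at least $c_0j$. This gives the last assertion, and completes the proof of Theorem \ref{thm:main}. \qed

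\section{Further applications}\label{sec:app}

We first note that
\begin{equation}\label{eq:higher}
|\na R|\le AR^{3/2}\quad\Longrightarrow\quad|\na^kRm|\le C(n,k,A)R^{1+k/2}.
\end{equation}
Indeed, the hypothesis says that $R^{-1/2}$ is $\frac A2$-Lipschitz. So $R\le4R(x)$ on the ball of radius $A^{-1}R(x)^{-1/2}$ about $x$, and Lemma \ref{lem:shi} applies.

\begin{proof}[Proof of Theorem \ref{thm:equiv}]
By Theorem \ref{thm:main} for a constant sequence and \eqref{eq:higher}, (a) implies (b). Clearly (b) implies (c) and (d). On $\Sigma\times\R^{n-2}$, we have from \eqref{eq:cigar}
\[
\frac{|\na R|^2}{R^3}=\frac{\Delta R+2|Rc|^2}{R^2}=\frac{1-R}R,
\]
which is unbounded. Both quantities are scale-invariant and pass to limits in normal coordinates. Hence each of (c) and (d) implies (a).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:uniform}]
By \eqref{eq:higher}, it suffices to treat $k=1$. If there were no uniform constant, Theorem \ref{thm:main} would give points at which $|Rc|^2/R^2\to\frac12$ and $|t|R\to\infty$. This violates both inequalities.
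\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:backward}]
Suppose $|\na Rm|/R^{3/2}$ is bounded on $M\times(-\infty,-i]$ for some $i$. By \eqref{eq:higher}, $\pa_tR^{-1}$ is bounded there, so $\liminf_{t\to-\infty}|t|R(x,t)>0$, a contradiction. Hence Theorem \ref{thm:main} applies to the sequence $g_i(t)=g(t-i)$, $t\le0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:steady}]
Normalize so that $R+|\na f|^2=1$. The soliton generates an ancient solution by pullback along the flow of $\na f$. The results of \cite{Ch09,LN20} quoted in Section \ref{sec:pre} need no curvature bound, so $|Rm|\le CR\le C$, and this solution belongs to $\cA_n$. If it has no cigar limit, then Theorem \ref{thm:equiv} gives $\langle\na R,\na f\rangle=\pa_tR\le AR^2$ for some $A>0$.

Let $x$ be a point with $R(x)\le\frac14$. Follow the integral curve of $\na f$ from $x$ for time $(2AR(x))^{-1}$. Along it $R\le2R(x)\le\frac12$, so $f$ increases at the rate $|\na f|^2\ge\frac12$. Since $|\na f|\le1$, we conclude that
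\[
\frac1{4AR(x)}\le\sup f-f(x)\le\sup f-f(p)+d(p,x).\qedhere
\]
\end{proof}

\appendix
\section{A criterion for convergence to the cigar}

The following lemma was used in Section \ref{sec:proof}. It is a local form of Hamilton's characterization of the cigar among eternal solutions on surfaces \cite{Ha95}.

\begin{lem}\label{lem:cigar}
Let $(M_j,g_j(t))\in\cA_n$ and $w_j\in M_j$. Suppose that $R(w_j,-1)=1$, and that
\[
R\le1+\tfrac1j,\qquad G\le\tfrac1j\qquad\text{on }\{(z,t):-1\le t\le0,\ d_t(w_j,z)\le j\}.
\]
Then a subsequence of $(M_j,g_j(0),w_j)$ converges to $\Sigma\times\R^{n-2}$ in normal coordinates.
\end{lem}

\begin{proof}
Take a local limit at $(w_j,0)$. For $-1\le t\le0$ it satisfies $G=0$ and $R\le1$, and $R(0,t)=1$ because $\pa_tR\ge0$. By Lemma \ref{lem:G}, $Rc$ has rank two near $(0,0)$. Since the sectional curvature is nonnegative, Hamilton's strong maximum principle \cite[Section 8]{Ha86} shows that $\ker Rc$ is parallel and independent of time. So, near $(0,0)$, the limit is the product of a flat factor and a Ricci flow on a surface.

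On the surface, $H=\pa_t\log R-|\na\log R|^2$ is nonnegative by \eqref{eq:harnack} and vanishes at $(0,0)$. Moreover, by \cite{Ha88},
\[
\pa_tH=\Delta H+2\langle\na\log R,\na H\rangle+2\left|\na^2\log R+\tfrac R2g\right|^2.
\]
By the strong maximum principle, $H\equiv0$, and hence $\na^2\log R=-\frac R2g$. Along a unit speed geodesic from the origin at time $0$, the function $u=\log R$ therefore solves $u''=-\frac12e^u$ with $u(0)=u'(0)=0$. Thus $R=\cosh^{-2}(s/2)$, and by the Jacobi equation the metric is \eqref{eq:cigar} near the origin.

It remains to extend the convergence to all of $\R^n$. By Lemma \ref{lem:shi}, all derivatives of the curvature of $g_j(0)$ are uniformly bounded on $B_0(w_j,j-1)$. By the Jacobi equation, a subsequence of the tensors $\exp_{w_j}^*g_j(0)$ converges in $C^\infty_{\rm loc}(\R^n)$, and so do the components of $Rm$ in radially parallel frames. The limiting components determine the limiting tensor.

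Along each ray, these components are real-analytic functions of arclength. Indeed, near any parameter value they are the curvature components along a geodesic in the final slice of a local limit, and such slices are real-analytic by \cite{Ko13}. Near the origin they agree with the components for $\Sigma\times\R^{n-2}$. Hence they agree along the entire ray, and the lemma follows.
\end{proof}

\end{document}
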